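\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbf X}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}

\title{Equidistribution of distances on spheres over prime fields\\ and sharp Erd\H os--Falconer exponents for spheres and simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hart, Iosevich, Koh and Rudnev showed that $Cq^{d/2}$ points on the unit sphere in $\F_q^d$ determine a positive proportion of all distances. They asked whether $q^{(d-1)/2+\epsilon}$ points suffice when $d$ is odd. We prove this for prime $q$ in a stronger form: all but $o(q)$ distances occur, with asymptotically the expected frequency. The exponent is best possible. Over arbitrary fields of odd order we reach the same conclusion with the exponent $\frac{d-1}2+\frac13$. As an application, we show that $\frac{d+k-1}2$ is the exact exponent at which subsets of $\F_p^d$ determine almost all $k$-simplices, whenever $2\le k<d$ and $d-k$ is odd.
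\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $\F_q$ is a field of large odd order $q$, and $p$ denotes a prime. For $x\in\F_q^d$ and $E\subset\F_q^d$ put
$$\|x\|=x_1^2+\dots+x_d^2,\qquad \Delta(E)=\{\|x-y\|:x,y\in E\}.$$
How many points must a subset of the sphere $S=\{x:\|x\|=1\}$ have before its distances fill a positive proportion of the field?

Iosevich and Rudnev \cite{IR} proved that any $Cq^{(d+1)/2}$ points of $\F_q^d$ determine every distance. Hart, Iosevich, Koh and Rudnev \cite{HIKR} found that this exponent cannot be lowered in odd dimensions, and that subsets of the sphere do better.

\begin{theorem}[{\cite[Theorem 2.8(i)]{HIKR}}]\label{old}
If $d\ge3$, $E\subset S$ and $|E|\ge Cq^{d/2}$ with $C$ large, then $|\Delta(E)|\ge cq$.
\end{theorem}

For even $d$ this exponent is optimal. For odd $d$ the sphere has even dimension $d-1$, and the following possibility was left open in \cite[Remark 2.9]{HIKR}.

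\begin{question}\label{question}
Let $d$ be odd, $E\subset S$ and $|E|\ge q^{\frac{d-1}2+\epsilon}$. Must $|\Delta(E)|\ge cq$?
\end{question}

This is the curved counterpart of the Erd\H os--Falconer conjecture, which predicts the exponent $d/2$ in flat space of even dimension $d$. The flat problem has seen much progress. In the plane, the exponent $4/3$ is due to Chapman, Erdo\u gan, Hart, Iosevich and Koh \cite{CEHIK}, see also \cite{BHIPR}. The exponent $5/4$ over prime fields is due to Murphy, Petridis, Pham, Rudnev and Stevens \cite{MPPRS}. Zhang \cite{Zh} obtained $\frac d2+\frac13$ in all even dimensions, and Pham, Shen and Xue \cite{PSX} reduced every even dimension to the plane.

The closest work to ours is that of Pham, Shen, Tran and Xue \cite{PSTX}. Building on Lewko's Szemer\'edi--Trotter theorem in arbitrary fields \cite{Le} (see also \cite{MX}), they proved that $Cp^{d/2}\log p$ points of $\F_p^d$, $d$ even, determine at least $cp/\log p$ distances. None of these results applies to Question \ref{question}, and we know of no improvement of Theorem \ref{old} for general subsets of the sphere.

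We answer Question \ref{question} affirmatively over prime fields, and we obtain $(1-o(1))p$ distances. Sets in $\F_p^d$ can be sliced into spheres, so this also gives sharp results on triangles and simplices for arbitrary sets.

As in the work of Elekes and Sharir \cite{ES} and Guth and Katz \cite{GK}, we count rigid motions by turning pairs of points into lines in three-space; see \cite{RS} for the spherical version. The rich-point theorem of \cite{PSTX} allows fewer than $p^2/6$ lines. We have more, and sampling them gives only bounds as large as the main term, whereas we need an error term smaller than the main term. Two arguments supply it.
\begin{itemize}
\item Moderate deviations from the mean are controlled by the method of multiplicities \cite{DKSS}, with two different multiplicities as in \cite{LSW}. This part works in every finite field.
\item Large deviations are controlled by interpolation in point and direction variables, an idea taken from \cite{Le} and \cite{PSTX}. We follow it with a zero estimate, in the style of Philippon \cite{Ph} and Nesterenko \cite{Ne}, that places no limit on the number of lines.
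\end{itemize}
The use of orientation-reversing motions and of dyadic isotropic fibres appears for the split plane in \cite{PSTX}. Our passage to higher dimensions is an averaged, spherical form of the extraction in \cite{PSX}.

Two limitations should be stated. When $q$ is not prime we reach only the exponent $\frac{d-1}2+\frac13$, so Question \ref{question} is not settled here for such fields. We also do not improve the bounds of \cite{HIKR} for $A\cdot A+A\cdot A$.

We write $U\lesssim V$ if $U\le CV$ with $C$ depending at most on $d$, and $U\approx V$ if $U\lesssim V\lesssim U$. The symbol $o(1)$ refers to $q\to\infty$ with $d$ and $\epsilon>0$ fixed. We assume throughout that $q$ is large.

\section{Statement of results}

\subsection{Key incidence estimate}
Let $d=2m+1\ge3$, let $x\cdot y$ be any non-degenerate symmetric bilinear form on $\F_q^d$, and put $S_\rho=\{x:x\cdot x=\rho\}$. For $E\subset S_\rho$ and $E'\subset S_{\rho'}$ with $\rho\rho'\ne0$, define
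$$\nu(t)=|\{(x,y)\in E\times E':x\cdot y=t\}|,\qquad T=\{t\in\F_q:t^2\ne\rho\rho'\}.$$

\begin{theorem}\label{key}
Let $N\ge q^m$ and $|E|,|E'|\le N$. If $q$ is prime, then
\begin{equation}\label{varp}
\sum_{t\in T}\Big(\nu(t)-\frac{|E||E'|}q\Big)^2\lesssim q^{m-1}N^3(\log q)^{14}.
\end{equation}
For every odd $q$,
\begin{equation}\label{varq}
\sum_{t\in T}\Big(\nu(t)-\frac{|E||E'|}q\Big)^2\lesssim q^{\frac{3m-1}2}N^{\frac52}(\log q)^{14}.
\end{equation}
\end{theorem}

The Fourier method of \cite{HIKR} gives $2q^{2m}N^2$ on the right. At $N=q^m$, estimate (\ref{varp}) gains a full factor of $q$, up to logarithms.

\begin{corollary}\label{dots}
Let $N\ge q^m$ be an integer and $|E|,|E'|\ge N$. The number of $t\in T$ with $\nu(t)=0$ is
$$\lesssim q\,\frac{q^m}N(\log q)^{14}\quad\text{for prime }q,\qquad \lesssim q\Big(\frac{q^{m+1/3}}N\Big)^{3/2}(\log q)^{14}\quad\text{in general}.$$
On the other hand, for each $1\le j\le q-1$ there is $E\subset S_\rho$ with $|E|=jq^{m-1}$ that determines at most $j$ dot products.
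\end{corollary}

\begin{remark}
Both estimates in Theorem \ref{key} are sharp up to logarithms when $N\approx q^m$. For (\ref{varp}) take $j=\lfloor q/2\rfloor$ in Corollary \ref{dots}. For (\ref{varq}) take $q=r^2$ and the points of $S$ with coordinates in $\F_r$. In particular (\ref{varp}) is false without the assumption that $q$ is prime.
\end{remark}

\subsection{Arithmetic results}
On a two-dimensional sphere the dot product is a cross-ratio. This gives an expansion statement along an arbitrary graph.

\begin{theorem}\label{cross}
If $\Gamma\subset\F_p\times\F_p$ and $|\Gamma|\ge p^{1+\epsilon}$, then
$$\frac{(x-x')(y-y')}{(x-y)(x'-y')},\qquad (x,y),(x',y')\in\Gamma,\quad x\ne y,\quad x'\ne y',$$
takes $(1-o(1))p$ values.
\end{theorem}

\subsection{Distance set results}

\begin{theorem}\label{sphere}
Let $d\ge3$ be odd and $E\subset S\subset\F_q^d$. Suppose that either
\begin{enumerate}
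\item[(i)] $q$ is prime and $|E|\ge q^{\frac{d-1}2+\epsilon}$, or
\item[(ii)] $|E|\ge q^{\frac{d-1}2+\frac13+\epsilon}$.
\end{enumerate}
Then all but $o(q)$ elements of $\F_q$ occur as $\|x-y\|$ for $(1+o(1))|E|^2/q$ pairs $x,y\in E$. In particular $|\Delta(E)|=(1-o(1))q$.

The exponent in (i) cannot be lowered, even if one asks only for a positive proportion of the distances.
\end{theorem}

For $E\subset\F_p^d$ let $T_k(E)\subset\F_p^{\binom{k+1}2}$ be the set of edge-length vectors $(\|x_i-x_j\|)_{0\le i<j\le k}$ with all $x_i\in E$. It is shown in \cite{CEHIK} that $T_k(E)$ has positive density once $|E|\ge Cp^{(d+k)/2}$.

\begin{theorem}\label{simplex}
Let $2\le k<d$ with $d-k$ odd, and let $E\subset\F_p^d$ satisfy $|E|\ge p^{\frac{d+k-1}2+\epsilon}$. Then
$$|T_k(E)|=(1-o(1))p^{\binom{k+1}2}.$$
Moreover, for a proportion $1-o(1)$ of the choices of $x_0,\dots,x_{k-2}\in E$, the $2k-1$ remaining edge lengths take $(1-o(1))p^{2k-1}$ values as $x_{k-1},x_k$ range over $E$.

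There are sets with $|E|=p^{\frac{d+k-1}2}$ and $|T_k(E)|\lesssim p^{\binom{k+1}2-1}$.
\end{theorem}

For $k=2$ this says that in odd dimensions almost all triangles appear at the exponent $\frac{d+1}2$, which by \cite{HIKR} is already needed for distances.

\section{Proof of geometric results: rigid motions of a two-dimensional sphere}

In this section $d=3$ and $X=S_\rho$ with $\rho\ne0$, so $|X|=q^2\pm q$. Let $G$ be the set of the $q^3-q$ orthogonal maps of determinant $-1$. For $A\subset X$ put
$$I_A(g)=|\{a\in A:ga\in A\}|,\qquad \E(A)=\sum_{g\in G}\Big(I_A(g)-\frac{|A|^2}{|X|}\Big)^2.$$
Since $G$ is transitive on $X$, the number $|A|^2/|X|$ is the mean of $I_A$.

\begin{proposition}\label{motions}
Every $E\subset X$ with $|E|=n$ is a disjoint union of $O(\log^2q)$ sets $A$ with
$$\E(A)\lesssim\B(n)\log^2q,\qquad\text{where}\quad \B(n)=qn^{5/2}.$$
If $q$ is prime, the same holds with $\B(n)=n^3+qn^2$.
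\end{proposition}

\subsection{Pairs of points as lines}
After multiplying the form by a constant, we may take $\F_q^3$ to be the space of $2\times2$ matrices of trace zero, with $a\cdot b=\frac12\operatorname{tr}(ab)$. Then $X=\{a:a^2=\rho\}$, and $G$ consists of the maps $a\mapsto-\gamma a\gamma^{-1}$ with $\gamma\in PGL_2(\F_q)$. We identify $G$ with the set of points of $\PP^3(\F_q)$ that lie off the quadric $\Sigma=\{\det\gamma=0\}$.

All varieties are taken over $\overline{\F}_q$. Let $\XX$ be the surface $a^2=\rho$. Each $a\in\XX$ has eigenlines $a_1,a_2\in\PP^1$, for the eigenvalues $\sqrt\rho$ and $-\sqrt\rho$. This identifies $\XX$ with the complement of the diagonal in $\PP^1\times\PP^1$, and polynomials of degree at most $s$ on $\XX$ with forms of bidegree $(s,s)$. The isotropic directions are those along which $a_1$ or $a_2$ is constant. Elements of $G$ interchange these two families.

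Write $[\xi,\zeta]\in\Sigma$ for the matrix with kernel $\xi$ and image $\zeta$. For $a,b\in\XX$,
$$\ell_{a,b}=\{\gamma\in\PP^3:\gamma a+b\gamma=0\}$$
is the line through $[a_1,b_1]$ and $[a_2,b_2]$. It meets $\Sigma$ only in these two points, and it is defined over $\F_q$ when $a,b\in X$. For a fixed $A\subset X$ and $\gamma\in\PP^3(\F_q)$, let $I(\gamma)$ be the number of pairs $(a,b)\in A\times A$ with $\gamma\in\ell_{a,b}$. Then $I=I_A$ on $G$. We always count these lines by their pairs $(a,b)$.

Call $A$ \emph{level} if $|A|\le n$ and, for some $h$, the map $a\mapsto a_1$ is at most $h$-to-one on $A$ and takes at most $2n/h$ values there. Sorting the points of $E$ by the dyadic size of their fibres splits $E$ into $O(\log q)$ level sets. A subset of a level set is level.

\begin{lemma}\label{linear}
If $A$ is level, a surface of degree $D$ contains $\ell_{a,b}$ for at most $4nD$ pairs $(a,b)\in A\times A$.
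\end{lemma}

\begin{proof}
Let $\Phi$ define the surface. None of the lines lies in $\Sigma$, so we may assume that $\Phi|_\Sigma\ne0$. Let $A_1=\{a_1:a\in A\}$, and fix $\xi,\zeta\in A_1$. The lines with $(a_1,b_1)=(\xi,\zeta)$ pass through $[\xi,\zeta]$. Projection from this point identifies $(\PP^1\setminus\{\xi\})\times(\PP^1\setminus\{\zeta\})\subset\Sigma$ with an affine plane, respecting the product structure. So the directions of these lines lie in an $h\times h$ grid.

A line in the surface lies in its tangent cone. Hence the surface contains at most $h\operatorname{mult}_{[\xi,\zeta]}\Phi$ of these lines, and this is at most $h\operatorname{mult}_{[\xi,\zeta]}(\Phi|_\Sigma)$. The form $\Phi|_\Sigma$ has bidegree $(D,D)$. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, its multiplicities on $A_1\times A_1$ sum to at most $2D|A_1|\le4nD/h$.
\end{proof}

\subsection{The estimate over arbitrary fields}

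\begin{lemma}\label{mult}
There is an absolute constant $C_1\ge3$ with the following property. Let $P\subset\PP^3(\F_q)$ and $0<k\le q+1$, and consider lines $\ell$ defined over $\F_q$.
\begin{enumerate}
\item[(i)] If $k\ge C_1|P|^{1/3}$, the lines with $|\ell\cap P|\ge k$ lie on a surface of degree $\lesssim(|P|/k)^{1/2}$.
\item[(ii)] The lines with $\big||\ell\cap P|-\frac{|P|}{q^2+1}\big|\ge k$ lie on a surface of degree $\lesssim|P|k^{-2}+q|P|^{1/2}k^{-3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Select such lines one at a time, each containing at least $k/2$ points of $P$ not on the earlier ones, for as long as possible. At most $2|P|/k$ lines are selected. By counting parameters they lie on a surface of degree $\lesssim(|P|/k)^{1/2}$, and this degree is less than $k/2$ if $C_1$ is large. Every other line in question has more than $k/2$ points on the surface, so it lies in the surface.

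(ii) We have $|P|/(q^2+1)\le2|P|^{1/3}$. So if $k\ge C_1|P|^{1/3}$, the deviation can only be upwards, and (i) suffices. Otherwise put
$$\delta=\frac{|P|}{(q+1)(q^2+1)},\qquad s=\Big\lceil\frac{3(q+1)}k\Big\rceil,\qquad M=\big\lceil2\delta s^2+(\delta s^3)^{1/2}\big\rceil.$$
Here $\delta s^3\approx|P|/k^3\gtrsim1$. We treat each sign of the deviation separately. Assign the multiplicity $m(\gamma)=M\pm s$ to the points of $P$, and $m(\gamma)=M$ to the other points of $\PP^3(\F_q)$. A downward deviation can occur only if $k\le\delta(q+1)$, and then $M\ge s$, so the multiplicities are non-negative.

Multiplicity $m$ imposes $\binom{m+2}3<(m+1)^3/6$ conditions. Hence there is a non-zero form with these multiplicities and of degree $D=\lfloor(\sum_\gamma(m(\gamma)+1)^3)^{1/3}\rfloor$. Put $\tau=s/(M+1)$. By concavity of the cube root and the choice of $M$,
$$D\le(q+1)(M+1)\big(1+\delta(\pm\tau+\tau^2+\tau^3/3)\big)\le(q+1)(M+2\pm\delta s).$$
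If $\pm(|\ell\cap P|-\delta(q+1))\ge k$, the multiplicities along $\ell$ add up to at least
$$(q+1)(M\pm\delta s)+sk\ge(q+1)(M+3\pm\delta s)>D.$$
So the form vanishes on $\ell$. Finally, $D\lesssim qM\lesssim|P|k^{-2}+q|P|^{1/2}k^{-3/2}$.
\end{proof}

Let $A$ be level and put $\lambda=|A|^2/(q^2+1)$. By Lemmas \ref{linear} and \ref{mult}, for every $P\subset\PP^3(\F_q)$,
\begin{align*}
\Big|\sum_{\gamma\in P}(I(\gamma)-\lambda)\Big|&\lesssim\int_0^\infty\min\big(n^2,\ n|P|k^{-2}+nq|P|^{1/2}k^{-3/2}\big)\,dk\\
&\lesssim n^{3/2}|P|^{1/2}+n^{4/3}q^{2/3}|P|^{1/3}.
\end{align*}
Apply this to the sets where $\pm(I-\lambda)\ge r$. We obtain
$$|\{\gamma:|I(\gamma)-\lambda|\ge r\}|\lesssim n^3r^{-2}+qn^2r^{-3/2}.$$
Deviations smaller than $q^{-2}$ contribute $O(1)$ to the sum of squares. Summing over the remaining dyadic values of $r$ gives
\begin{equation}\label{moderate}
\sum_{g\in G}\min(|I(g)-\lambda|,R)^2\lesssim n^3\log q+qn^2R^{1/2}\qquad(1\le R\lesssim q^2).
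\end{equation}
The mean minimises the sum of squared deviations, so $\E(A)\le\sum_{g\in G}(I(g)-\lambda)^2$. Also $|I-\lambda|\le2n$ on $G$, and $n\lesssim q^2$. Taking $R=2n$ proves the first assertion of Proposition \ref{motions}.

\subsection{Sorting the points by curves}
For the rest of this section $q=p$ is prime. For an irreducible curve in $\XX$, let $e'$ and $e''$ be the degrees of the maps $a\mapsto a_1$ and $a\mapsto a_2$ on it. Its degree is $e=e'+e''$.

\begin{lemma}\label{sort}
The set $E$ is a disjoint union of $O(\log^2p)$ level sets $A$ of the following kind. There are a number $\sigma\ge1$ and a curve $C\subset\XX$ of degree $u$, with
$$u\lesssim\sigma,\qquad u\sigma\lesssim n.$$
The set $A$ is partitioned into sets $A^j\subset C_j$ with $|A^j|\lesssim\sigma e_j$, where the $C_j$ are the components of $C$ and $e_j=\deg C_j$. Moreover, one of the following holds.
\begin{enumerate}
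\item[(a)] $\sigma=\sqrt n$.
\item[(b)] All $e_j<p$. Either $e_j'\ge e_j''$ for all $j$, or $e_j'<e_j''$ for all $j$. Unless $C_j$ is a line, every point of $A^j$ is a smooth point of $C_j$ with non-isotropic tangent.
\end{enumerate}
\end{lemma}

\begin{proof}
Some polynomial of degree at most $\sqrt n$ vanishes on $E$ but not on $\XX$. Assign each point of $E$ to one component $C_j$ of its zero set that contains it, and let $E^j$ be the set assigned to $C_j$. If $|E^j|\le2\sqrt n\,e_j$, put $E^j$ in class (a).

Otherwise $e_j<\sqrt n/2<p$. If $C_j$ is not a line, neither partial derivative of its equation in the coordinates $(a_1,a_2)$ vanishes identically on it. So $C_j$ has $O(e_j^2)=O(\sqrt n\,e_j)$ points that are singular or have an isotropic tangent. Put the points of $E^j$ among these in class (a) too.

Sort the remaining points by whether $e_j'\ge e_j''$, and by the power of two $\sigma$ with $\sigma/2<|E^j|/e_j\le\sigma$. In each resulting class the components have total degree $u\le2n/\sigma\le\sigma$. Finally, intersect all the classes with the level sets of $E$.
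\end{proof}

Fix one such set $A$. We shall use the following property:
\begin{equation}\label{separate}
\begin{minipage}{0.85\textwidth}
for every irreducible curve $\Gamma\subset\XX$, some polynomial of degree $\lesssim\sigma$ vanishes on $A$ but not on $\Gamma$.
\end{minipage}
\end{equation}
Indeed, any union of components of $C$ is cut out by polynomials of degree at most $u$. This settles the case $\Gamma\not\subset C$. Now let $\Gamma=C_j$. For $s\ge e_j$, the polynomials of degree at most $s$ restrict to a space of dimension at least $se_j/2$ on $C_j$. So one of degree $\lesssim\sigma$ vanishes on $A^j$ but not on $C_j$. Multiply it by a polynomial of degree at most $u$ that vanishes on the other components but not on $C_j$.

\subsection{A zero estimate}
Put $Z=\XX\times\XX\subset\mathbb A^6$, and let $\overline Z$ be its closure in $\PP^6$. For $z=(a,b)\in Z$, the operator $\gamma\mapsto\gamma a-b\gamma$ is skew for the determinant form, and its image is the two-dimensional space underlying $\ell_z$. Hence the Pl\"ucker coordinates of $\ell_z$ are six independent linear forms in $z$. The origin is not on $\overline Z$, so $z\mapsto\ell_z$ extends to a morphism from $\overline Z$ to the Grassmannian. Define
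$$\overline\M=\{(\gamma,z)\in\PP^3\times\overline Z:\gamma\in\ell_z\}.$$
This is a $\PP^1$-bundle over $\overline Z$, of dimension five. Let $H_1$ and $H_2$ be the hyperplane classes of $\PP^3$ and $\PP^6$. Thus $H_2$ is also the Pl\"ucker class. For integers $D\ge B\ge1$ and an irreducible $W\subset\overline\M$, put
$$\deg_{D,B}W=(DH_1+BH_2)^{\dim W}\cdot W.$$
Since $H_1^4=0$, we have $\deg_{D,B}\overline\M\lesssim D^3B^2$. For an irreducible $Y\subset Z$, let $\widehat Y\subset\overline\M$ be the preimage of its closure.

\begin{lemma}\label{family}
Let $Y\subsetneq Z$ be irreducible and put $U=(D+\sigma)B$. Then
$$|Y\cap(A\times A)|\lesssim(U^2+nU)\,\frac{\deg_{D,B}\widehat Y}{D^3B^2}.$$
\end{lemma}

\begin{proof}
Let $j=\dim Y$ and $y=\deg Y$. When $j=2$, put $\omega=H_1^3\cdot\widehat Y$. A plane meets a line once, so $H_1H_2^j\cdot\widehat Y=y$. The lines meeting a fixed line form a Pl\"ucker hyperplane section, so $H_1^2H_2^{j-1}\cdot\widehat Y=y$ for $j\ge1$. When $j=3$ we have $H_1^3H_2\cdot\widehat Y=y/2$. This holds because every divisor class on the Grassmannian is a multiple of the Pl\"ucker class, and the Grassmannian has degree two.

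Both $H_1$ and $H_2$ are base-point free, so all mixed intersection numbers are non-negative. This gives the middle column of the following table. The lemma follows by comparing it with the last column, which we now prove.
$$\begin{array}{c|c|c}
j&\deg_{D,B}\widehat Y\gtrsim&|Y\cap(A\times A)|\lesssim\\ \hline
0&D&1\\
1&D^2y&\sigma y\\
2&D^2By+D^3\omega&ny+\sigma^2\omega\\
3&D^3By&n\sigma y
\end{array}$$

By (\ref{separate}), B\'ezout's theorem and induction on $j$, we always have $|Y\cap(A\times A)|\lesssim\sigma^jy$. If $j\ge2$ and $Y\not\subset C\times C$, the first cut can be made with a polynomial of degree at most $u$. This gives the bound $u\sigma^{j-1}y\lesssim n\sigma^{j-2}y$.

It remains to consider $Y=C_i\times C_l$. In case (a) the bound $\sigma^2y=ny$ suffices. In case (b), $Y$ contains $\lesssim\sigma^2e_ie_l$ points of $A\times A$, so it is enough to show that $\omega\ge e_ie_l/4$. Suppose that $e'\ge e''$ on all components; the other case is symmetric. For general $\xi,\zeta$, the pairs $z\in Y$ with $[\xi,\zeta]\in\ell_z$ form a finite set. It includes the $e_i'e_l'$ pairs with $(a_1,b_1)=(\xi,\zeta)$, which are distinct because the degrees are less than $p$. These give isolated points of an intersection of three members of $|H_1|$ on $\widehat Y$. Hence $\omega\ge e_i'e_l'\ge e_ie_l/4$ by \cite[Section 12.2]{Fu}.
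\end{proof}

Choose a plane in $\PP^3$ with no $\F_p$-point, and regard its complement as $\mathbb A^3$. Let $\M$ be the part of $\overline\M$ in $\mathbb A^3\times Z$. It is a smooth affine variety, and its non-empty fibres over $Z$ are affine lines. Three of the Pl\"ucker coordinates form a direction vector $v(z)$ of $\ell_z$. So
$$\partial=v(z)\cdot\nabla_\gamma$$
is a derivation of the coordinate ring of $\M$, namely differentiation along the fibres.

Let $R(D,B)$ be the space of functions on $\M$ given by polynomials of degree at most $D$ in $\gamma$ and at most $B$ in $z$. Then $\partial R(D,B)\subset R(D,B+1)$. The pair $(\gamma,a)$ can be chosen freely on an open subset of $\M$, so
\begin{equation}\label{dim}
\dim R(D,B)\ge D^3B^2/6.
\end{equation}

We need B\'ezout's inequality with multiplicities. If an ideal $\mathfrak a$ is generated by elements of $R(D,B)$, then
\begin{equation}\label{bezout}
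\sum_W\operatorname{length}(\mathcal O_{\M,W}/\mathfrak a)\,\deg_{D,B}\overline W\le\deg_{D,B}\overline\M,
\end{equation}
where $W$ runs over the irreducible components of the zero set of $\mathfrak a$ in $\M$. To see this, start from the cycle $\overline\M$. Repeatedly set aside the components on which all the generators vanish, and cut the others by a general linear combination of the generators. The total degree never increases. A component $W$ of codimension $c$ is set aside after $c$ cuts, and nothing containing it is set aside earlier. As $\M$ is smooth, its coefficient is the colength of the $c$ combinations in $\mathcal O_{\M,W}$, which is at least the colength of $\mathfrak a$.

\begin{lemma}\label{zero}
Let $1\le B\le D<p$, put $U=(D+\sigma)B$, and let $\Phi\in R(D,B)$ be non-zero. The number of $z\in A\times A$ such that $\Phi$ vanishes identically on the fibre over $z$ is
$$\lesssim U^2+nU+n\sigma\log p.$$
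\end{lemma}

\begin{proof}
Let $\mu$ be a large absolute constant, fixed below. We may assume that $p>4\mu$ and, after increasing the degrees, that $D\ge B\ge4\mu$. For $0\le i\le4$ let
$$\mathfrak a_i=(\Phi,\partial\Phi,\dots,\partial^{i\mu}\Phi),$$
and let $V_i\subset\M$ be its zero set. The generators lie in $R(D,2B)$.

A fibre on which $\Phi$ vanishes lies in every $V_i$. The largest dimension of a component of $V_i$ containing this fibre is between $1$ and $4$, and does not increase with $i$. So for some $i\le3$ the fibre lies in a common component $W$ of $V_i$ and $V_{i+1}$. Let $\mathfrak p$ be the ideal of $W$. There are two cases.

\emph{Case 1: $\partial\mathfrak p\subset\mathfrak p$.} All the $\partial^j\Phi$ vanish on $W$. Since $D<p$, Taylor's formula shows that $\Phi$ vanishes on every fibre meeting $W$. The union of these fibres is irreducible and lies in $V_i$, so it equals $W$. Thus $\overline W=\widehat Y$ for some $Y\subsetneq Z$. By (\ref{bezout}) and Lemma \ref{family}, all components of this kind together account for $\lesssim U^2+nU$ points of $A\times A$.

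\emph{Case 2: some $\phi\in\mathfrak p$ has $\partial\phi\notin\mathfrak p$.} In $\mathcal O_{\M,W}$ consider the ideals
$$J_l=\{f:\ \partial^jf\in\mathfrak p\ \text{ for }0\le j\le l\},\qquad0\le l\le\mu.$$
They decrease strictly, because $\phi^l\in J_{l-1}\setminus J_l$ for $1\le l\le\mu<p$. Since $\mathfrak a_{i+1}\subset\mathfrak p$, we have $\mathfrak a_i\subset J_\mu$. Hence the length of $\mathcal O_{\M,W}/\mathfrak a_i$ exceeds $\mu$.

By (\ref{bezout}), the components in Case 2 have total degree $\lesssim D^3B^2/\mu$, with a constant independent of $\mu$. An irreducible projective variety of degree $e$ and dimension at most $4$ imposes at most $e+4$ conditions on linear forms. Apply this in the embedding of $\overline\M$ given by $R(D,B)$, and use (\ref{dim}). If $\mu$ is large enough, we find a non-zero
$$\Phi'\in R(\lceil D/2\rceil,\lceil B/2\rceil)$$
that vanishes on all the components in Case 2.

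Now repeat the argument with $\Phi'$. At step $l$ use the degrees
$$D_l=\max(\lceil2^{-l}D\rceil,4\mu),\qquad B_l=\max(\lceil2^{-l}B\rceil,4\mu).$$
After $O(\log p)$ steps $D_l=4\mu$. Then all derivatives of order greater than $4\mu$ vanish, so $V_4$ is a union of fibres. All its components are as in Case 1, and the process stops. At step $l$ the parameter $U_l=(D_l+\sigma)B_l$ is $\lesssim2^{-l}U+\sigma$. Summing $U_l^2+nU_l$ and using $\sigma\lesssim n$ proves the lemma.
\end{proof}

\subsection{Rich motions over prime fields}
Put $r_0=C_0\max(1,n^2/p^2)$, where $C_0$ is a large absolute constant. Then $\lambda\le r_0$, and (\ref{moderate}) gives
$$\E(A)\lesssim n^3\log p+pn^2+\sum_{g\in G:\ I(g)\ge r_0}I(g)^2.$$
To finish the proof of Proposition \ref{motions}, we show that the last sum is $\lesssim(n^3+pn^2)\log^2p$.

\emph{Motions with $I(g)\ge2u^2$, in case (b).} Let $I'(g)$ count the points $a\in A^j$ with $ga\in A^i$ and $gC_j=C_i$, over all $i$ and $j$. By B\'ezout's theorem, $I(g)\le I'(g)+u^2$. Since $g$ interchanges $e'$ and $e''$, the equality $gC_j=C_i$ forces $e_j'=e_j''$, so these curves are not lines. Given $a\in A^j$ and $b\in A^i$, a motion that contributes this pair must carry the non-isotropic tangent of $C_j$ at $a$ to the tangent of $C_i$ at $b$. At most two elements of $G$ send $a$ to $b$ and do this. Hence $\sum_gI'(g)\le2n^2$, and
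$$\sum_{I(g)\ge2u^2}I(g)^2\le4\sum_gI'(g)^2\le8n^3.$$

\emph{The remaining motions.} Let $r_0\le r\le n$, and in case (b) assume also that $r\le2u^2$. In both cases
\begin{equation}\label{sig}
\sigma\lesssim n/\sqrt r.
\end{equation}
Put $P=\{g\in G:I(g)\ge r\}$. We claim that
\begin{equation}\label{rich}
r^2|P|\lesssim n^3+n^3r^{-1/4}(\log p)^{3/2}+pn^2.
\end{equation}
Summing (\ref{rich}) over dyadic $r$ will complete the proof.

Write $|P|=Kn^3/r^2$. We may assume that $K$ exceeds a large constant. Put
$$k_0=\frac{r|P|}{2n^2}=\frac{Kn}{2r}\ge2.$$
Let $L(k)$ be the number of $z\in A\times A$ with $|\ell_z\cap P|\ge k$. The lines with fewer than $k_0$ points of $P$ contribute at most $r|P|/2$ incidences. Therefore
\begin{equation}\label{sum}
r|P|\lesssim\sum_kkL(k),\qquad k=k_0,2k_0,4k_0,\ldots\le p+1.
\end{equation}
For $k\ge C_1|P|^{1/3}$, Lemmas \ref{linear} and \ref{mult}(i) give $L(k)\lesssim n(|P|/k)^{1/2}$. These terms contribute $\lesssim n(p|P|)^{1/2}$ to (\ref{sum}).

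For $k_0\le k<C_1|P|^{1/3}$ put
$$B=\big\lceil21(|P|/k^3)^{1/2}\big\rceil,\qquad D=\lceil kB\rceil-1.$$
Then $B\lesssim(|P|/k^3)^{1/2}$, and
$$B\le kB/2\le D\lesssim(|P|/k_0)^{1/2}\lesssim n/\sqrt r.$$
In particular $D<p$ if $C_0$ is large.

We seek $\Phi\in R(D,B)$ such that $\partial^j\Phi$ vanishes at every point of $\M$ lying over $P$, for all $j<B$. The points over $g\in P$ are $(g;a,ga)$ with $a\in\XX$, and there $\partial^j\Phi$ is a polynomial of degree at most $2B$ in $a$. So we impose at most $|P|B(2B+1)^2\le9|P|B^3$ linear conditions. By (\ref{dim}), the dimension of $R(D,B)$ is at least $k^3B^5/48>9|P|B^3$. Hence a non-zero $\Phi$ exists.

If $|\ell_z\cap P|\ge k$, the restriction of $\Phi$ to the fibre over $z$ has at least $k$ zeros of order at least $B$. Its degree is at most $D<kB$, so it vanishes identically. By (\ref{sig}),
$$U=(D+\sigma)B\lesssim\frac n{\sqrt r}\Big(\frac{|P|}{k^3}\Big)^{1/2}\lesssim\frac nK\Big(\frac{k_0}k\Big)^{3/2}.$$
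Lemma \ref{zero} now gives
$$L(k)\lesssim\frac{n^2}K\Big(\frac{k_0}k\Big)^{3/2}+\frac{n^2\log p}{\sqrt r}.$$
Inserting these bounds in (\ref{sum}), we get
$$r|P|\lesssim\frac{r|P|}K+\frac{n^2|P|^{1/3}\log p}{\sqrt r}+n(p|P|)^{1/2}.$$
As $K$ is large, the first term can be absorbed, and (\ref{rich}) follows. This proves Proposition \ref{motions}. \qed

\section{Proof of Theorem \ref{key} and Corollary \ref{dots}}

Below, $\B$ is either function in Proposition \ref{motions}, the second being allowed only for prime $q$.

\subsection{Dimension three}
Let $X=S_\rho$ and $X'=S_{\rho'}$ lie in $\F_q^3$. For functions $f$ on $X$ and $f'$ on $X'$, put
$$\nu_{f,f'}(t)=\sum_{a\cdot a'=t}f(a)f'(a').$$

\begin{lemma}\label{weights}
Let $f$ and $f'$ take values in $\{0,1,\dots,q^m\}$. Let $n>0$, and put $\N(f)^2=\|f\|_1^2/n+\|f\|_2^2$. Then
$$\Big\|\nu_{f,f'}-\frac{\|f\|_1\|f'\|_1}q\Big\|_{\ell^2(T)}\lesssim\frac{\B(n)^{1/2}}n\,\N(f)\N(f')(\log q)^7.$$
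\end{lemma}

\begin{proof}
First let $f,f'$ be the indicators of sets $A,A'$. Write $\nu=\nu_{f,f'}$ and $\kappa=|A||A'|/q$. If $a\cdot a'\in T$, then $a$ and $a'$ span a non-degenerate plane. By Witt's theorem, any two pairs in $X\times X'$ with the same dot product in $T$ are related by an orthogonal map. Composing with the reflection in this plane if necessary, we may take the map in $G$. Therefore
$$\sum_{t\in T}\nu(t)^2\le\sum_{g\in G}I_A(g)I_{A'}(g)\le\frac{|G||A|^2|A'|^2}{|X||X'|}+\big(\E(A)\E(A')\big)^{1/2}.$$
The first term on the right is $q\kappa^2+O(\kappa^2)$. A plane section of either sphere has at most $2q$ points, so $\sum_{t\notin T}\nu(t)\le4q(|A||A'|)^{1/2}$. Expanding the square and using $|A|,|A'|\lesssim q^2$, we obtain
\begin{equation}\label{pair}
\sum_{t\in T}(\nu(t)-\kappa)^2\lesssim\big(\E(A)\E(A')\big)^{1/2}+(|A||A'|)^{3/2}.
\end{equation}

In general, write $f=\sum_j2^j1_{E_j}$ in binary, with $O(\log q)$ terms. Then $2^j|E_j|\le\|f\|_1$ and $4^j|E_j|\le\|f\|_2^2$. So for $\frac12\le\alpha\le1$,
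$$2^j|E_j|^\alpha\le\|f\|_1^{2\alpha-1}\|f\|_2^{2-2\alpha}\le n^{\alpha-\frac12}\N(f).$$
It follows that $2^j\B(|E_j|)^{1/4}\lesssim\B(n)^{1/4}n^{-1/2}\N(f)$.

Split each $E_j$ by Proposition \ref{motions}, and do the same for $f'$. There are $O(\log^6q)$ pairs of pieces. For pieces of $E_j$ and $E'_l$, the square root of the right side of (\ref{pair}) is $\lesssim\big(\B(|E_j|)\B(|E'_l|)\big)^{1/4}\log q$. The triangle inequality in $\ell^2(T)$ finishes the proof.
\end{proof}

\subsection{Higher dimensions}
We first record the Fourier bound from \cite{HIKR}. Let $\chi$ be a non-trivial additive character. A vector can be written as $sx$, with $s\ne0$ and $x\in E$, in at most two ways. So Cauchy--Schwarz and orthogonality give
\begin{equation}\label{fourier}
\sum_{t\in\F_q}\Big(\nu(t)-\frac{|E||E'|}q\Big)^2=\frac1q\sum_{s\ne0}\Big|\sum_{x\in E,\,y\in E'}\chi(s\,x\cdot y)\Big|^2\le2q^{2m}|E||E'|.
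\end{equation}
This implies Theorem \ref{key} when $N\ge q^{m+1}$. So assume $N\le q^{m+1}$, and put $n=N/q^{m-1}\ge q$. If $m=1$, the theorem is Lemma \ref{weights} applied to the indicators of $E$ and $E'$. Let $m\ge2$.

Choose a totally isotropic subspace $W$ of dimension $m-1$ uniformly at random. Then $W^\perp/W$ is a non-degenerate space of dimension three, and the dot product on $W^\perp$ descends to it. For a coset $a\in W^\perp/W$ put $f(a)=|E\cap a|$ and $f'(a)=|E'\cap a|$. These functions are supported on the spheres of radii $\rho$ and $\rho'$ in $W^\perp/W$.

By Witt's theorem, for $x\in S_\rho$ the probability that $x\in W^\perp$ is $|S_\rho\cap W^\perp|/|S_\rho|\approx q^{1-m}$. Conditionally on this event, $W$ is uniform among the totally isotropic $(m-1)$-subspaces of $x^\perp$. The space $x^\perp$ is non-degenerate of dimension $2m$. Its type $\eta=\pm1$ does not depend on $x\in S_\rho$. It has $q^{m-1}(q^m-\eta)$ vectors of each non-zero norm, of which $q^{m-1}(q-\eta)$ lie in $W^\perp$. It has $\approx q^{2m-1}$ non-zero isotropic vectors, of which $O(q^m)$ lie in $W^\perp$ and $q^{m-1}-1$ lie in $W$. Hence, for non-zero $z\in x^\perp$, the conditional probabilities satisfy
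\begin{align*}
\Pr(z\in W^\perp)&=\frac{q-\eta}{q^m-\eta}&&\text{if }z\cdot z\ne0,\\
\Pr(z\in W^\perp)&\lesssim q^{1-m},\qquad\Pr(z\in W)\lesssim q^{-m}&&\text{if }z\cdot z=0.
\end{align*}

Let $y\in S_{\rho'}$ with $x\cdot y=t$. Write $y=(t/\rho)x+z$, so that $z\in x^\perp$ and $z\cdot z=\rho'-t^2/\rho$. Given $x\in W^\perp$, we have $y\in W^\perp$ exactly when $z\in W^\perp$. Consequently
\begin{equation}\label{transfer}
\mathbb E\,\nu_{f,f'}(t)=c\,\nu(t)\quad\text{for all }t\in T,
\end{equation}
where $c\approx q^{2-2m}$ does not depend on $t$.

Applying the same probabilities to pairs $x,y\in E$ gives
\begin{align*}
\mathbb E\|f\|_1^2&\lesssim q^{2-2m}|E|^2+q^{1-m}|E|\lesssim n^2,\\
\mathbb E\|f\|_2^2&\lesssim q^{1-m}\big(|E|+q^{-m}|\{(x,y)\in E\times E:x\cdot y=\rho\}|\big)\lesssim n.
\end{align*}
In the last step we used (\ref{fourier}), which bounds the number of these pairs by $|E|^2/q+2q^m|E|\lesssim q^mN$. Thus $\mathbb E\,\N(f)^2\lesssim n$, and likewise for $f'$.

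Take expectations in Lemma \ref{weights}, and use (\ref{transfer}), Minkowski's inequality and Cauchy--Schwarz. We find a constant $\kappa$ with
\begin{equation}\label{almost}
\sum_{t\in T}(\nu(t)-\kappa)^2\lesssim q^{4m-4}\B(n)(\log q)^{14}.
\end{equation}
We may replace $\kappa$ by the mean of $\nu$ on $T$. At most two values lie outside $T$, so by (\ref{fourier}) this mean is $|E||E'|/q+O(q^{m-1}N)$. Replacing it by $|E||E'|/q$ therefore costs $O(q^{2m-1}N^2)$, which is acceptable since $N\ge q^m$.

For prime $q$ we have $\B(n)\lesssim n^3$, and (\ref{almost}) becomes (\ref{varp}). With $\B(n)=qn^{5/2}$ it becomes (\ref{varq}). \qed

\subsection{Proof of Corollary \ref{dots}}
Pass to subsets of size $N$. Each missing $t\in T$ contributes $N^4/q^2$ to the left sides of (\ref{varp}) and (\ref{varq}), which gives the two bounds.

For the example, fix $W$ as above, with $W=0$ if $m=1$. Choose a non-degenerate plane in $W^\perp/W$ and a vector $a$ in it with $a\cdot a=\rho$. The rotation group of this plane is cyclic of order $q\pm1$; let $\theta$ generate it. Let $E$ be the union of the cosets $a,\theta a,\dots,\theta^{j-1}a$. Then $|E|=jq^{m-1}$, and $\theta^ia\cdot\theta^la$ depends only on $|i-l|$. \qed

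\section{Proof of the arithmetic result}

Discard the at most $p$ diagonal points of $\Gamma$. The map
$$(x,y)\longmapsto a=\frac1{x-y}\begin{pmatrix}x+y&-2xy\\2&-x-y\end{pmatrix}$$
injects the remaining points into the sphere $a^2=1$ in the space of matrices of trace zero. A direct computation gives
$$a\cdot a'=\tfrac12\operatorname{tr}(aa')=1-2\,\frac{(x-x')(y-y')}{(x-y)(x'-y')}.$$
Theorem \ref{cross} now follows from Corollary \ref{dots} with $m=1$. \qed

\section{Distances: proofs of Theorems \ref{sphere} and \ref{simplex}}

\subsection{Proof of Theorem \ref{sphere}}
On $S$ we have $\|x-y\|=2-2x\cdot y$. Apply Theorem \ref{key} with $E'=E$ and $N=|E|$. Under either hypothesis, the relevant bound is $o(|E|^4/q)$. Chebyshev's inequality then shows that $\nu(t)=(1+o(1))|E|^2/q$ for all but $o(q)$ values of $t$.

The example in Corollary \ref{dots} with $j=\lfloor q/\log q\rfloor$ has $\approx q^{(d-1)/2}/\log q$ points and $o(q)$ distances. This proves the last assertion. \qed

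\subsection{Proof of Theorem \ref{simplex}}
We begin with the estimate for pinned stars, which goes back to \cite{CEHIK}. Let $1\le j\le k-1$. For $\mathbf x\in E^j$ and $\mathbf t\in\F_p^j$ put
$$E_{\mathbf x}(\mathbf t)=\{y\in E:\|y-x_i\|=t_i\text{ for all }i\}.$$
By Plancherel's identity, averaging over $\mathbf x\in E^j$ gives
$$\mathbb E_{\mathbf x}\sum_{\mathbf t}\big(|E_{\mathbf x}(\mathbf t)|-|E|p^{-j}\big)^2=p^{-j}\sum_{\mathbf s\ne0}\mathbb E_{\mathbf x}\Big|\sum_{y\in E}\chi\Big(\sum_is_i\|y-x_i\|\Big)\Big|^2\le p^d.$$
For the last step, choose $i$ with $s_i\ne0$, extend the sum over $x_i$ to all of $\F_p^d$, and use orthogonality.

Since $p^d=o(|E|^2p^{-j})$, for almost all $\mathbf x$ the vector of distances from $\mathbf x$ to a random point of $E$ is within $o(1)$ of uniform in total variation. Adding one vertex at a time, we see that the edge-length vector of a random base $\mathbf x=(x_0,\dots,x_{k-2})\in E^{k-1}$ is within $o(1)$ of uniform. The Gram determinant of the base is a non-zero polynomial in these lengths. Hence almost every base is \emph{good}, in the following sense:
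\begin{itemize}
\item the vectors $x_i-x_0$ span a non-degenerate subspace $U$ of dimension $k-2$;
\item $|E_{\mathbf x}(\mathbf t)|\ge\frac12|E|p^{1-k}$ for all but $o(p^{k-1})$ vectors $\mathbf t$.
\end{itemize}

Fix a good base and translate so that $x_0=0$. The space $U^\perp$ is non-degenerate of dimension $2m+1$, where $m=\frac{d-k+1}2\ge1$. Write $y=y_U+y^\perp$ according to the decomposition $U\oplus U^\perp$. The vector $\mathbf t$ of distances from $y$ to the base corresponds bijectively to the pair $(y_U,\|y^\perp\|)$. So for almost all $\mathbf t$, the set $E_{\mathbf x}(\mathbf t)$ is a translate of a subset of a sphere of non-zero radius in $U^\perp$, with at least $\frac12p^{m+\epsilon}$ points.

Take two such vectors $\mathbf t,\mathbf t'$. For $y\in E_{\mathbf x}(\mathbf t)$ and $z\in E_{\mathbf x}(\mathbf t')$, the distance $\|y-z\|$ equals a constant minus $2y^\perp\cdot z^\perp$. By Corollary \ref{dots} it takes $(1-o(1))p$ values. This proves the assertion about the $2k-1$ remaining edges. The good bases realise almost all edge-length vectors of a base, so the assertion about $T_k(E)$ follows as well.

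For sharpness, let $W\subset\F_p^d$ be totally isotropic of dimension $\frac{d-k+1}2$. Such a subspace exists because the Witt index is $\frac{d-1}2$ for odd $d$, and is at least $\frac{d-2}2$ for even $d$, in which case $k\ge3$. The set $E=W^\perp$ has $p^{(d+k-1)/2}$ points. The form has rank $k-1$ on it, so the Gram determinant of every $k$-simplex in $E$ vanishes. Thus $T_k(E)$ lies in a hypersurface of degree $k$, and $|T_k(E)|\lesssim p^{\binom{k+1}2-1}$. \qed

\end{document}
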